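\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\begin{document}

\title{Line partitions of projective geometries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A near resolvable $2$-$(v,2,1)$ design over $\F_q$, also called a line partition of PG$(\F_q^v)$, is a partition of the lines of this space into spreads of hyperplanes. It is the $q$-analog of a near one-factorization of the complete graph, and it can exist only for $v$ odd. The existence problem was studied by Fuji-Hara, Jimbo and Vanstone in the 1980s. It was solved for $v=2^i-1$ and in some small cases, but remained open in general even for $v=5$.

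We prove that such a design exists for every odd $v\geq3$ and every prime power $q\geq3$. The proof is constructive and needs no computer. For $q=2$ we obtain the family $v=3\cdot2^i-1$. As a consequence, for $q\geq3$ there are graph decompositions over $\F_q$ of index one whose blocks are hyperplanes for every odd $v$. We also show that a conjecture of Buratti, Naki\'c and Wassermann on Singer-graceful graphs fails for large $q$.
\end{abstract}

{\small\noindent{\bf Keywords:} design over a finite field; near resolvable design; line partition; spread; parallelism; graph decomposition.

\medskip\noindent{\bf Mathematics Subject Classification:} 05B05, 05B25, 51E20, 51E23.}

\section{Introduction}

The edges of the complete graph $\K_v$ split into perfect matchings when $v$ is even, and into matchings missing one vertex when $v$ is odd. In the $q$-analog, vertices and edges become the points and lines of PG$(\F_q^v)$. For even $v$ one then asks for a {\it parallelism}, that is, a partition of the lines into spreads. For odd $v$ one asks for a partition of the lines into spreads of hyperplanes.

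Buratti, Naki\'c and Wassermann \cite[Section 10.2]{BNW} call the latter a {\it near resolvable $2$-$(v,2,1)_q$ design}, and they relate it to their theory of graph decompositions over a finite field. Geometers know it as a {\it line partition}. Fuji-Hara, Jimbo and Vanstone \cite{FJV,FV} constructed line partitions for all $q$ when $v=2^i-1$. The other examples known to us are small ones, including $v=5$ with $q\in\{2,3,5,8,9\}$. Some were found in the study of difference systems of sets for code synchronization \cite{FMT,T}; see also \cite{HZ}.

The existence theorem for subspace designs \cite{KSS} does not apply here, since it concerns blocks of fixed dimension, whereas each class of a line partition fills a hyperplane. Our main result settles the problem over every field with more than two elements.

\begin{thm}\label{main}
Let $q\geq3$ be a prime power and let $v\geq3$. A near resolvable $2$-$(v,2,1)_q$ design exists if and only if $v$ is odd.

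For $q=2$, such a design exists for every odd $v\geq3$ of the form $2^i-1$ or $3\cdot2^i-1$.
\end{thm}

The binary case is not settled in general. The reason is explained at the end of the paper.

Write $v=2a-1$ and fix a subspace $W$ of dimension $a$. A single formula gives pairwise disjoint spreads for all the hyperplanes that do not contain $W$. These spreads are built from Hall spreads of solids, as are the classical parallelisms of PG$(\F_q^4)$ \cite{Be74,D}. If $a$ is even, the unused lines can be distributed among the remaining hyperplanes by induction. If $a\geq5$ is odd, they cannot. We then rebuild some of the spreads so as to set free a larger family of lines, which can be arranged by lifting a line partition of a quotient space.

The paper is organized as follows. Section 2 fixes the notation, and Section 3 provides the parallelisms that we need. Section 4 contains the basic construction. It is completed in Section 5 for $v\equiv3\pmod4$ and in Section 6 for $v=5$. Section 7 prepares the case $v\equiv1\pmod4$, which is treated in Section 8. In Section 9 we return to graph decompositions.

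\section{Notation and terminology}

We write $F=\F_q$ and $[n]_q=(q^n-1)/(q-1)$. Unless otherwise stated, spaces and linear maps are over $F$, and dimensions are vector space dimensions. {\it Points}, {\it lines} and {\it planes} are the subspaces of dimension $1$, $2$ and $3$. A point is often denoted by one of its non-zero vectors. Two subspaces are {\it skew} if they have no common point. A {\it spread} of a space is a set of lines partitioning its points, so it exists only in even dimension.

\begin{defn}
A {\it parallelism} of a space is a partition of its lines into spreads. A {\it line partition} is a partition of its lines into classes, one for each hyperplane $H$, such that the class of $H$ is a spread of $H$.
\end{defn}

A parallelism of $F^n$ has $[n-1]_q$ spreads. A line partition of $F^v$ is a near resolvable $2$-$(v,2,1)_q$ design in the sense of \cite{BNW}, and clearly $v$ must be odd. The space $F^3$ has a trivial line partition.

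Let $U$ and $K$ be spaces and let $L$ be a line of $U$. The points $(x,w)$ of $U\times K$ with $0\neq x\in L$ are said to lie {\it over} $L$. The {\it graph} of $M\in\Hom(L,K)$ is the line $\{(x,M(x))\mid x\in L\}$. A {\it spread set} in $\Hom(L,K)$ is a set of $|K|$ maps, any two of which have an injective difference. Its graphs partition the points over $L$. It is {\it linear} if it is a subspace.

We will repeatedly use the familiar reversal of a regulus. Let $M,N\in\Hom(L,K)$ with $N$ injective. The $q+1$ lines
\begin{equation}\label{switch}
\la (x,M(x)),\,(0,N(x))\ra,\qquad x\mbox{ a point of }L,
\end{equation}
are pairwise skew. They cover the same points as the $q$ graphs of the maps in $M+FN$ together with the line $0\times N(L)$.

Finally, we need the following result on blocking sets.

\begin{thm}[\cite{Be80}]\label{block}
A set of points that meets every hyperplane and contains no line has at least $q+\sqrt q+1$ points. In particular, it has more than $q+2$ points.
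\end{thm}

\section{Resolvable $2$-$(v,2,1)_q$ designs}

Parallelisms of $F^n$ were constructed for $n=4$ in \cite{Be74,D} and for $n$ a power of $2$ in \cite{Be74}. For all even $n$ they were constructed when $q=2$ in \cite{Ba} and when $q\in\{3,4,8,16\}$ in \cite{XF}. We need them for all $q$, so we include a proof. The idea of reducing the question to a property of PG$(\F_q^4)$ is due to Xu and Feng \cite{XF}.

\begin{lem}\label{solid}
Let $\cD$ be the spread of $\F_{q^2}\times\F_{q^2}$ formed by the one-dimensional $\F_{q^2}$-subspaces. To each $L\in\cD$ one can assign a list of $q^2+q$ spreads, each having only the line $L$ in common with $\cD$, so that every line outside $\cD$ occurs exactly $q^2$ times in all the lists together.
\end{lem}
\begin{proof}
Put $L_\infty=0\times\F_{q^2}$. The lines skew to $L_\infty$ are the graphs $[\alpha,\beta]$ of the maps $x\mapsto\alpha x+\beta x^q$, and $\cD$ consists of $L_\infty$ and the lines $[\alpha,0]$.

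Let $\cA$ be the list of all $q^2-1$ affine $F$-lines of $\F_{q^2}$ not through $0$, with one line of each direction listed a second time. Then $\cA$ has $q$ members of each direction, hence $q^2+q$ in all. Each $\beta\neq0$ lies in $m(\beta)\geq q$ members.

For $\alpha\in\F_{q^2}$ and $A\in\cA$, take the spread $\{L_\infty\}\cup\{[\alpha,\beta]\mid\beta\in\F_{q^2}\}$. Replace $L_\infty$ and the lines with $\beta\in A$ by the corresponding lines (\ref{switch}). As $A$ varies, this gives the list of $[\alpha,0]$. In these lists a line $[\alpha,\beta]$ with $\beta\neq0$ occurs $q^2+q-m(\beta)$ times. A line $\la(x,w),(0,z)\ra$ with $x,z\neq0$ occurs for $\alpha$ and $A=\beta_0+F\delta$ if and only if
$$\delta x^q\in Fz\quad\mbox{and}\quad \alpha x+\beta_0x^q\in w+Fz.$$
This leaves $q$ choices for $A$ and then $q$ choices for $\alpha$.

The list of $L_\infty$ consists of the spreads $\{L_\infty\}\cup\{[\alpha,\beta]\mid\alpha\in\F_{q^2}\}$ with $\beta\neq0$, each taken $m(\beta)-q$ times. Its length is $q(q^2+q)-q(q^2-1)=q^2+q$.
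\end{proof}

\begin{prop}\label{par}
For all $q$ and all $m\geq1$, the space $F^{2m}$ has a parallelism.
\end{prop}
\begin{proof}
By \cite{Be74,D} we may assume $m\geq3$. Write the space as $U\times F^2$ with $U=\F_{q^2}^{m-1}$, and let $\cD$ be the set of one-dimensional $\F_{q^2}$-subspaces of $U$. Apply Lemma \ref{solid} in every two-dimensional $\F_{q^2}$-subspace $\Lambda$ of $U$. For $L\in\cD$ and $1\leq i\leq q^2+q$, let $\cS(L,i)$ be the union, over all $\Lambda\supset L$, of the $i$-th spread in the list of $L$. This is a spread of $U$.

A line $L'\notin\cD$ of $U$ lies in just one $\Lambda$, so it belongs to $\cS(L,i)$ for exactly $q^2$ pairs $(L,i)$. Split $\Hom(L',F^2)$ into the $q^2$ cosets of a linear spread set and give one coset to each of these pairs.

For $L\in\cD$, take a parallelism $\cR(L,0),\dots,\cR(L,q^2+q)$ of $L\times F^2$ with $0\times F^2\in\cR(L,0)$. For $i\geq1$, the lines of $\cR(L,i)$ and the graphs of the maps given to $(L,i)$ form a spread of $U\times F^2$. The union of all the $\cR(L,0)$ is one more spread. Every line has been used once.
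\end{proof}

\section{The basic construction}\label{basic}

From now on $v=2a-1$ with $a\geq3$. Let $E=\F_{q^a}$, let $\Tr:E\to F$ be the trace, and put
$$Y=\ker\Tr,\qquad V=Y\times E,\qquad W=0\times E.$$
Thus $\dim V=v$. Every hyperplane of $E$ has the form $dY=\{w\mid\Tr(w/d)=0\}$ for a unique point $d$ of $E$.

\subsection{Hyperplanes and lines}

The hyperplanes of $V$ containing $W$ are the spaces $Y'\times E$, with $Y'$ a hyperplane of $Y$. Each of the others is
$$H(d,t)=\{(x,\,tx+dz)\mid x,z\in Y\}$$
for a unique point $d$ of $E$, its {\it direction}, and a unique coset $t+Fd$ in $E$.

There are three kinds of lines in $V$.
\begin{itemize}
\item The lines of $W$.
\item The {\it vertical} lines, which meet $W$ in a point. Each of them is
$$\ell(x,d,t)=\la(x,tx),\,(0,dx)\ra$$
for a unique point $x$ of $Y$, a unique point $d$ of $E$, again called its direction, and a unique coset $t+Fd$.
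\item The graphs of the maps in $\Hom(L,E)$, where $L$ is a line of $Y$. We identify such a map with its graph.
\end{itemize}

An element $t\in E$ will also denote the {\it scalar} map $x\mapsto tx$. For each line $L$ of $Y$ fix a basis $x_1,x_2$, and define the {\it level} of $M\in\Hom(L,E)$ by
$$\lambda_L(M)=x_1M(x_2)-x_2M(x_1).$$
The map $\lambda_L$ is $E$-linear, and its kernel consists of the scalar maps. A change of basis multiplies it by an element of $F^*$. In particular, for any basis $x,y$ of $L$,
\begin{equation}\label{rankone}
M(x)=0\quad\Longrightarrow\quad\lambda_L(M)\in F^*xM(y).
\end{equation}
Since $x_1Y$ and $x_2Y$ are distinct hyperplanes of $E$, we also have
\begin{equation}\label{onto}
\lambda_L(\Hom(L,dY))=E\qquad\mbox{for all }d\neq0.
\end{equation}

\subsection{Standard spreads}

\begin{defn}\label{adm}
An {\it admissible system} assigns to each line $L$ of $Y$ a map $f_L\in\Hom(L,Y)$ so that:
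\begin{itemize}
\item[(i)] for every point $x$ of $Y$, the rule $L\mapsto\la x,f_L(x)\ra$ permutes the lines of $Y$ through $x$;
\item[(ii)] the level $\gamma_L=\lambda_L(f_L)$ is non-zero for every $L$.
\end{itemize}
\end{defn}

Call $f\in\End(L)$ {\it elliptic} if it has no eigenvector. Condition (i) holds whenever all the $f_L$ are elliptic, and these can be chosen independently of one another.

To find their levels, put $\theta=x_2/x_1$. If $f(x_1)=\alpha x_1+\beta x_2$ and $f(x_2)=\alpha'x_1+\beta'x_2$, then
\begin{equation}\label{ell}
\lambda_L(f)=x_1^2\,h(\theta),\qquad h(s)=\alpha'+(\beta'-\alpha)s-\beta s^2.
\end{equation}
The map $f$ is elliptic exactly when $h$ is an irreducible quadratic over $F$, and every irreducible quadratic occurs.

\begin{prop}\label{standard}
Given an admissible system, let $\cS(d,t)$ consist of the vertical lines $\ell(x,d,t)$ for all points $x$ of $Y$, and of the maps
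$$t+\alpha d+\beta df_L\qquad(\alpha\in F,\ \beta\in F^*)$$
for all lines $L$ of $Y$. Then $\cS(d,t)$ is a spread of $H(d,t)$. For fixed $d$, these spreads partition the set formed by the vertical lines of direction $d$ and, for each $L$, the maps in $\Hom(L,E)$ with level in $F^*d\gamma_L$.
\end{prop}
\begin{proof}
All the lines of $\cS(d,t)$ lie in $H(d,t)$. The vertical ones partition the points $(x,tx+dz)$ for which $x,z$ are linearly dependent, and the others contain no such point. If $x,z$ are independent, condition (i) gives a unique $L$ through $x$ and unique $\alpha\in F$, $\beta\in F^*$ with $z=\alpha x+\beta f_L(x)$. Hence $\cS(d,t)$ is a spread.

For the last assertion, note that $t+\alpha d$ runs once through $E$ as $\alpha$ and the coset $t+Fd$ vary, and that $E+\beta df_L$ is the set of all maps of level $\beta d\gamma_L$.
\end{proof}

We call the $\cS(d,t)$ the {\it standard spreads}. Together they contain every line exactly once, except for the lines of $W$ and the scalar maps. The latter are the lines of the subspaces
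$$Y_t=\{(x,tx)\mid x\in Y\},\qquad t\in E.$$

\section{The case $v\equiv3\pmod4$}

Repeated use of the next result, starting from $v=3$, gives the orders found in \cite{FJV,FV}.

\begin{thm}\label{even}
Let $q$ be any prime power and let $a\geq4$ be even. If $F^{a-1}$ has a line partition, then so does $F^{2a-1}$.
\end{thm}
\begin{proof}
We first find an admissible system. If $q\geq3$, there are several monic irreducible quadratics and at most one vanishes at $\theta$. By (\ref{ell}), every line then has an elliptic map of non-zero level.

If $q=2$, start with any elliptic maps. The level is zero exactly when $L$ is a one-dimensional $\F_4$-subspace. Such lines are pairwise skew, and they span an $\F_4$-subspace $Z$ of $Y$. As $\dim Y$ is odd, there is a point $p\in Y\setminus Z$. On each of these lines choose two points $y,z$ and form the triangle $y,z,p$. No two of the triangles have a common side.

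On a side $\la u,w\ra$ with opposite vertex $r$, redefine the map by $f(u)=r$ and $f(w)=r+w$. Then $f(u+w)=w$. So the permutations in Definition \ref{adm}(i) interchange the two sides at each vertex and fix all other lines. The new level of each side is $yz+p(y+z)$. It is non-zero because $yz/(y+z)\in\la y,z\ra\subseteq Z$.

Now give each $H(d,t)$ its standard spread. Take a line partition of $Y$ and, by Proposition \ref{par}, a parallelism of $W$. Both have $[a-1]_q$ classes, so we can match them. To the hyperplane $Y'\times E$ give all the scalar maps on the lines in the class of $Y'$, together with the matching spread of $W$. This is a spread of $Y'\times E$, because the scalar maps form a spread set in $\Hom(L,E)$. Every line has been used once.
\end{proof}

\section{An exchange and the case $v=5$}

When $a$ is odd, the hyperplanes of $Y$ have no spreads and the last argument fails. The following exchange is the first part of the remedy.

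\begin{lem}\label{exchange}
Let $a$ be odd and suppose that $F^a$ has a line partition. Fix an admissible system, and let $\cR_t$ be an arbitrary spread of $Y_t$ for each $t\in E$. Consider the lines of $W$, the lines of all the $\cR_t$, and the lines of the standard spreads with direction $d\notin Y$. These lines can be partitioned into one spread of each $H(d,t)$ with $d\notin Y$, and one spread of $\la x\ra\times E$ for each point $x$ of $Y$.
\end{lem}
\begin{proof}
Fix $d_1\in E$ of trace $1$ and a linear map $A:Y\to Y$ without eigenvectors. The points of $E$ outside $Y$ are represented by the elements $d=d_1+y$ with $y\in Y$. Put $t_d=A(y)$. For each $\mu\in F$, the element
$$t_d+\mu d=\mu d_1+(A+\mu)(y)$$
runs once through the elements of trace $\mu$. Hence the cosets $t_d+Fd$ partition $E$.

Take a line partition of $W$, and denote by $\mathcal W_c$ the class of the hyperplane $0\times cY$. For $d\notin Y$, the vertical lines of $\cS(d,t_d)$ cover exactly the disjoint union of $0\times dY$ and the $q$ spaces $Y_t$ with $t\in t_d+Fd$. Replace these lines by $\mathcal W_d$ and the corresponding $q$ spreads $\cR_t$. Each $\cR_t$ is used once in this way. The other standard spreads are left unchanged.

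Let $x$ be a point of $Y$. The removed lines $\ell(x,d,t_d)$, with $d\notin Y$, partition the points of $\la x\ra\times E$ outside $0\times xY$. Together with $\mathcal W_x$ they form the required spread. Now every class $\mathcal W_c$ has been used once.
\end{proof}

\begin{thm}\label{five}
For every prime power $q$, the space $F^5$ has a line partition.
\end{thm}
\begin{proof}
Here $a=3$, so $Y$ is a line. An elliptic map of $Y$ has non-zero level, since $E$ has no quadratic subfield. Apply Lemma \ref{exchange} with $\cR_t=\{Y_t\}$, and keep the standard spreads with direction in $Y$. The spaces $\la x\ra\times E$ are exactly the hyperplanes containing $W$.
\end{proof}

\section{Spread sets with prescribed levels}

In this section $q\geq3$, and $a\geq5$ is odd. For a line $L$ of $Y$ put
$$L^2=\la x_1^2,x_1x_2,x_2^2\ra=\lambda_L(\End(L)).$$
This space has dimension $3$, because $a$ is odd.

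\subsection{Avoiding $q+2$ lines}

\begin{lem}\label{lines}
Suppose that $q+2$ distinct lines of a vector space over $F$ are given, no three of them coplanar, and that one of them, $\ell_\infty$, is skew to all the others. Then some subspace of codimension $2$ is skew to all of them.
\end{lem}
\begin{proof}
Let $B$ be the set of points on the given lines. Call a line {\it extra} if it is contained in $B$ and is not a given line. Each given line meets an extra line in at most one point.

Suppose that two extra lines meet in a point $P$. At most $q+1$ given lines avoid $P$, and each of the two extra lines meets at least $q$ of those. So at least $q-1\geq2$ given lines meet both away from $P$, and therefore lie in their plane. It follows that $\ell_\infty$ is not in this plane. Thus two extra lines that meet $\ell_\infty$ have no common point outside $\ell_\infty$. There are consequently at most $\lfloor(q+1)^2/q\rfloor=q+2$ of them.

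If both extra lines through $P$ miss $\ell_\infty$, the same count puts $q\geq3$ given lines in a plane, which is excluded. So the extra lines missing $\ell_\infty$ are pairwise skew, and there are at most $q+1$ of them. In all, there are at most $2q+3$ extra lines.

Choose a linear functional $\varphi$ uniformly at random. It vanishes on some given line with probability less than $(q+2)/q^2$; the inequality is strict because $\varphi=0$ vanishes on all of them. An extra line $m$ meets at least three given lines, so two of these span a four-dimensional space with $m$. Hence $\varphi$ vanishes on $m$, but on no given line, with probability at most $q^{-2}(1-1/q)^2$. We have
$$\frac{q+2}{q^2}+\frac{(2q+3)(q-1)^2}{q^4}=1-\frac{(q-3)(q^3-q+1)}{q^4}\leq1.$$
So for some $\varphi$ the set $B\cap\ker\varphi$ contains no line, and then it has at most $q+2$ points. By Theorem \ref{block} some hyperplane misses this set. Its intersection with $\ker\varphi$ is the required subspace.
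\end{proof}

\begin{prop}\label{spreadset}
Let $L$ be a line of $Y$, let $d\in E^*$, and let $C$ be a subspace of $E$ of dimension $a-2$. Assume that $C\neq dL^2$ and that $C\not\subseteq dxY$ for every point $x$ of $L$. Then there is a linear spread set $\Sigma\subseteq\Hom(L,dY)$ that contains the scalar map $d$ and satisfies $\lambda_L(\Sigma)=C$.
\end{prop}
\begin{proof}
Dividing by $d$, we may assume $d=1$. Put $k=a-3$ and
$$N=\{M\in\Hom(L,Y)\mid\lambda_L(M)\in C\}.$$
By (\ref{onto}), $\dim N=2k+2$, and the space $N_\infty$ of scalar maps in $N$ has dimension $k+1$. For a point $x$ of $L$, let $N_x=\{M\in N\mid M(x)=0\}$. By (\ref{rankone}), $\dim N_x=\dim(C\cap xY)=k$.

Let $\overline N=N/F$ be the quotient by the multiples of the scalar map $1$. It has dimension $2k+1$. The images $A_\infty$ and $A_x$ of $N_\infty$ and $N_x$ are $q+2$ subspaces of dimension $k$. It is enough to find a subspace of dimension $k+1$ skew to all of them. Indeed, its preimage $\Sigma$ has dimension $a-1$ and meets each $N_x$ trivially, so it is a spread set. Also $\Sigma\cap N_\infty=F$, which gives $\lambda_L(\Sigma)=C$.

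The space $A_x$ consists of the classes of those maps in $N$ that have $x$ as an eigenvector. This has three consequences:
\begin{itemize}
\item $A_\infty$ is skew to every $A_x$;
\item two different spaces $A_x$ share at most one point, and that point lies in the plane $\Pi=\End(L)/F$;
\item no point lies in three different spaces $A_x$.
\end{itemize}
Hence three lines taken from three different $A_x$ can be coplanar only if their plane is $\Pi$.

If $k=2$, the hypothesis $C\neq L^2$ says that $\Pi\not\subseteq\overline N$, and Lemma \ref{lines} applies directly. If $k>2$, pass $k-2$ times to a hyperplane of the current space that contains none of the $q+2$ current subspaces. If $\Pi\subseteq\overline N$, require also that the first hyperplane does not contain $\Pi$. This is possible, since at each step there are at most $q+3<q^3$ subspaces to avoid, each of dimension at least $3$. We reach a space of dimension $k+3$ that meets $A_\infty$ and the $A_x$ in lines satisfying the hypotheses of Lemma \ref{lines}. That lemma now gives the required subspace.
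\end{proof}

\subsection{Choosing the levels}

Fix a non-zero $e\in Y$. If $3$ divides $a$, choose it so that
\begin{equation}\label{e}
e\F_{q^3}\not\subseteq Y.
\end{equation}
This is possible, because the elements violating (\ref{e}) form the kernel of the trace to $\F_{q^3}$, which has dimension $a-3$.

\begin{prop}\label{choice}
Let $L$ and $D$ be lines of $Y$ with $e\in D$. There are an elliptic map of $L$ with level $\gamma\neq0$, an element $g\neq0$, and a subspace $C$, such that $\gamma Y=Fg\oplus C$ and:
\begin{itemize}
\item[(i)] $g\notin exY$ for every point $x$ of $L$;
\item[(ii)] $C\neq dL^2$ and $C\not\subseteq dxY$ for every point $d\neq\la e\ra$ of $D$ and every point $x$ of $L$.
\end{itemize}
\end{prop}
\begin{proof}
The vectors of $L$ are the elements $x_1u(\theta)$, with $u\in F[s]$ of degree at most $1$. The degree $b$ of $\theta$ over $F$ is odd, so $b=3$ or $b\geq5$. By (\ref{ell}), the level of an elliptic map is therefore non-zero, and it is not a product of two elements of $L$.

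When $b=3$, put $X=x_1\F_{q^3}$. In this case (\ref{e}) gives
\begin{equation}\label{cubic}
e\in X\quad\Longrightarrow\quad X\cap Y=L.
\end{equation}

\smallskip\noindent{\it Choice of $\gamma$.} We claim that some elliptic map has a level $\gamma$ with
\begin{equation}\label{gamma}
\gamma\neq dx\qquad\mbox{for all }d\in D,\ x\in L.
\end{equation}
There are three linearly independent irreducible quadratics $h_1,h_2,h_3$ over $F$. For $q=3$ take $s^2+1$ and $s^2\pm s-1$. For $q\geq4$ there are $q(q-1)/2>q$ monic ones, too many to lie on an affine line. Put $\gamma_i=x_1^2h_i(\theta)$. If all three levels violate (\ref{gamma}), then $D$ contains three elements
$$d_i=x_1h_i(\theta)/u_i(\theta),\qquad u_i\neq0,\quad\deg u_i\leq1.$$

Let $b\geq5$. The $d_i$ are linearly dependent. Clearing denominators gives a polynomial relation of degree at most $4$ for $\theta$, so the rational functions $h_i/u_i$ are linearly dependent. Now $h_i/u_i$ has a pole at the root of $u_i$, or a double pole at infinity if $u_i$ is constant. If no other $u_j$ is proportional to $u_i$, this pole cannot cancel, and $h_i/u_i$ does not occur in the relation. So the terms that do occur have proportional denominators. This contradicts the independence of the $h_i$.

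Let $b=3$. Then all the $d_i$ lie in $X$. They are not all proportional, since the independent elements $\gamma_i$ cannot lie in one line $d_1L$. Hence $D\subseteq X$, and $D=L$ by (\ref{cubic}). Then $\gamma_1$ is a product of two elements of $L$, a contradiction. This proves the claim.

Put $G=\gamma Y$. By (\ref{gamma}), $G\cap dxY$ is a hyperplane of $G$ for all points $d$ of $D$ and $x$ of $L$.

\smallskip\noindent{\it Choice of $g$.} Suppose that no $g\in G$ satisfies (i). Then the $q+1$ hyperplanes $G\cap exY$ cover $G$. By the dual of Theorem \ref{block}, they share a subspace of codimension $2$ in $G$. By trace duality, the elements $1/(ex)$ and $1/\gamma$ then span a space of dimension $3$.

On the other hand, the inverses of any $r\leq b$ distinct points of $L$ are linearly independent. Indeed, the rational functions $1/u$ are independent for pairwise non-proportional $u$, and clearing $r$ denominators gives a polynomial of degree at most $r-1$. As $q+1\geq4$, we must have $b=3$. Moreover $1/\gamma$ lies in the span $(ex_1)^{-1}\F_{q^3}$ of the elements $1/(ex)$. Since $\gamma\in x_1^2\F_{q^3}$, this gives $e\in X$.

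For each point $x$ of $L$ we have $\gamma/x\in X\setminus L$, so $\gamma/x\notin Y$ by (\ref{cubic}). But then $g=e\gamma\in G$ satisfies (i), a contradiction.

\smallskip\noindent{\it Choice of $C$.} There are $q^{a-2}\geq q^3$ hyperplanes of $G$ that do not contain $g$. Condition (ii) excludes at most $q+q(q+1)<q^3$ of them.
\end{proof}

\section{The case $v\equiv1\pmod4$}

\begin{thm}\label{odd}
Let $q\geq3$ and let $a\geq5$ be odd. If $F^a$ has a line partition, then so does $F^{2a-1}$.
\end{thm}
\begin{proof}
By Proposition \ref{par}, $Y$ has a parallelism. It has $[a-2]_q$ spreads, and this is also the number of lines $D$ of $Y$ through $e$. Index the spreads as $\mathcal P_D$. For each $L\in\mathcal P_D$, apply Proposition \ref{choice} to $L$ and $D$. We obtain an elliptic map $f_L$ of level $\gamma_L$ and a decomposition
$$G_L=\gamma_LY=Fg_L\oplus C_L.$$
The maps $f_L$ form an admissible system. We build the line partition in four steps.

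\medskip\noindent{\bf Step 1: the directions outside $Y$.}
For $d\notin Y$, give each $H(d,t)$ its standard spread. By Proposition \ref{standard}, this uses the vertical lines with direction outside $Y$ and, for each $L$, the maps with level outside $G_L$.

\medskip\noindent{\bf Step 2: the directions in $Y$ other than $e$.}
For each $D$, choose a bijection $d\mapsto\beta_d$ from the $q$ points of $D$ other than $\la e\ra$ onto $F$. Fix such a point $d$, and let $L\in\mathcal P_D$. Proposition \ref{spreadset} gives a linear spread set $\Sigma\subseteq\Hom(L,dY)$ with $d\in\Sigma$ and $\lambda_L(\Sigma)=C_L$. By (\ref{onto}) there is $M\in\Hom(L,dY)$ of level $\beta_dg_L$. Both $\Sigma$ and $M$ depend on $d$ and $L$ only.

The maps in $t+M+\Sigma$ partition the points of $H(d,t)$ over $L$. Replace the $q$ maps in $t+M+Fd$ by the $q+1$ vertical lines
$$\ell(x,\,d,\,t+M(x)/x),\qquad x\mbox{ a point of }L.$$
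By (\ref{switch}), this covers the line $0\times dL$ in addition. Doing so for all $L\in\mathcal P_D$ gives a spread of $H(d,t)$.

Let us see which lines are used as the coset $t+Fd$ varies. Each point $x$ of $Y$ lies on one line of $\mathcal P_D$, so every vertical line of direction $d$ is used once. Comparing dimensions, the scalar maps in $\Sigma$ are exactly those in $Fd$. Hence the sets $t+M+\Sigma$ partition the maps with level in $\beta_dg_L+C_L$. The maps that were removed form the set $M+E$ of all maps of level $\beta_dg_L$.

Altogether, this step uses the vertical lines with direction in $Y$ other than $e$ and, for each $L$, the maps with level in $G_L\setminus Fg_L$.

\medskip\noindent{\bf Step 3: the direction $e$ and the hyperplanes containing $W$.}
Consider the surjection
$$\pi:V\to\overline V=Y\times F,\qquad(x,w)\mapsto(x,\Tr(w/e)).$$
Its kernel is $K=0\times eY$. Let $o$ be the point $(0,1)$ of $\overline V$. The preimages of the hyperplanes of $\overline V$ not through $o$ are the $H(e,t)$. The preimages of those through $o$ are the $Y'\times E$.

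A line $m$ of $\overline V$ not through $o$ is the graph of a functional $\varphi$ on a line $L$ of $Y$. Put
$$\Sigma(m)=\{M\in\Hom(L,E)\mid\lambda_L(M)\in Fg_L,\ \Tr(M(x)/e)=\varphi(x)\mbox{ for all }x\in L\}.$$
The maps with level in $Fg_L$ form a space of dimension $a+1$, and every $\varphi$ is already induced by a scalar map. So $\Sigma(m)$ is a coset of the $(a-1)$-dimensional space
$$\Sigma_0=\{M\in\Hom(L,eY)\mid\lambda_L(M)\in Fg_L\}.$$
This is a spread set. Indeed, if $M\in\Sigma_0$ vanishes at a point $x$, then $\lambda_L(M)\in exY$ by (\ref{rankone}). By Proposition \ref{choice}(i) its level is zero, so $M$ is scalar, and hence $M=0$. It follows that $\Sigma(m)$ partitions the points of $\pi^{-1}(m)$ outside $K$. The sets $\Sigma(m)$ partition the maps left over by Steps 1 and 2.

Since $\dim\overline V=a$, we can fix a line partition of $\overline V$.

The class of $\pi(H(e,t))$ projects onto a spread $\mathcal Q_t$ of $Y$, which depends only on $t+Fe$. Give $H(e,t)$ the sets $\Sigma(m)$ for all $m$ in this class. If $m$ lies over $L\in\mathcal Q_t$, then $\Sigma(m)$ contains the $q$ scalar maps in $t+Fe$. Replace them by the lines $\ell(x,e,t)$, with $x$ a point of $L$. As in Step 2, we obtain a spread of $H(e,t)$, and each vertical line of direction $e$ is used once. The removed maps form, for each $t\in E$, a spread $\cR_t$ of $Y_t$, namely the copy of $\mathcal Q_t$.

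The class of $\pi(Y'\times E)$ has exactly one line through $o$, say $\la x\ra\times F$. Give $Y'\times E$ the sets $\Sigma(m)$ for all the other lines $m$ of this class. They partition the points of $Y'\times E$ outside $\la x\ra\times E$. Every line through $o$ belongs to exactly one class, so $Y'\mapsto\la x\ra$ is a bijection from the hyperplanes of $Y$ to its points.

\medskip\noindent{\bf Step 4: the exchange.}
The unused lines are now those of $W$ and of the spreads $\cR_t$. What is still missing is one spread of $\la x\ra\times E$ for each point $x$ of $Y$. Lemma \ref{exchange}, applied to the spreads of Step 1, uses exactly these lines and provides exactly these spreads.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We already know that $v$ must be odd. The case $v=3$ is trivial and the case $v=5$ is Theorem \ref{five}. For $q\geq3$ and $v=2a-1\geq7$, use induction on $v$, applying Theorem \ref{even} if $a$ is even and Theorem \ref{odd} if $a$ is odd. For $q=2$, apply Theorem \ref{even} repeatedly, starting from $v=3$ or $v=5$. Each application doubles $v+1$.
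\end{proof}

\section{Graph decompositions whose blocks are hyperplanes}

Following \cite{BNW}, a {\it $2$-$(v,\Gamma,1)$ design over $\F_q$} is a decomposition of the complete graph on the points of $F^v$ into copies of $\Gamma$ whose vertex sets are subspaces. Viewing each class of a line partition as a union of cliques, we obtain the following.

\begin{cor}\label{graphs}
Let $q\geq3$, let $v\geq3$ be odd, and let $\Gamma$ be the graph of order $[v-1]_q$ whose components are copies of $\K_{q+1}$. Then there is a $2$-$(v,\Gamma,1)$ design over $\F_q$.
\end{cor}

A different route to such designs is proposed in \cite{BNW}. A $q$-regular graph of order $[v-1]_q$ is {\it Singer-graceful} if its vertices can be labeled bijectively by a Singer $([v]_q,[v-1]_q,[v-2]_q)$ difference set so that each non-zero group element is the difference of exactly one ordered pair of adjacent labels. Conjecture 10.2 of \cite{BNW} implies that all these graphs are Singer-graceful, and Conjecture 9.2 implies it for the connected ones. A count shows that both conjectures fail.

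\begin{prop}
Fix an odd $v\geq5$. Among the labeled $q$-regular graphs of order $[v-1]_q$, the proportion of Singer-graceful ones tends to $0$ as $q\to\infty$. For all large $q$, some connected graph of this kind is not Singer-graceful.
\end{prop}
\begin{proof}
Put $n=[v-1]_q$. The group has $qn/2$ pairs of opposite non-zero elements. Each pair arises from $[v-2]_q<n/q$ edges of the complete graph on the difference set, and a graceful labeling selects one of them. So there are at most $n!\,(n/q)^{qn/2}$ labeled Singer-graceful graphs.

Since $q=o(\sqrt n)$, the formula of McKay and Wormald \cite{MW} shows that the number of labeled $q$-regular graphs of order $n$ is
$$\frac{(qn)!\,\exp(O(q^2))}{(qn/2)!\,2^{qn/2}\,(q!)^n}=(n/q)^{qn/2}\exp\left(\frac{qn}{2}+O(n\log q)\right).$$
As $\log n!=O(n\log q)$, the proportion is at most $\exp(-qn/2+O(n\log q))$. The last assertion follows because almost all these regular graphs are connected \cite{CFR}.
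\end{proof}

\section*{Conclusion}

The existence of near resolvable $2$-$(v,2,1)_q$ designs is now decided for every $q\geq3$. For $q=2$ the only missing step is Theorem \ref{odd}. Its proof needs $q\geq3$ in Lemma \ref{lines} and, more seriously, in Proposition \ref{choice}, where we choose among three irreducible quadratics while $\F_2$ has only one. Admissible systems with non-elliptic maps, like the one in Theorem \ref{even}, may supply the missing freedom. Our construction does not use a Singer cycle of $V$, and we leave open the existence of cyclic line partitions, which are the ones used in \cite{FMT,T}.

\end{document}
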